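\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[$\mathscr{A}$-Quasiconvexity and Singular Sets]{$\mathscr{A}$-Quasiconvexity and the Size of the Singular Set}
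\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J50, 49J45, 28A78}
\keywords{Partial regularity, $\mathscr{A}$-quasiconvexity, singular sets, Hausdorff measures, rigidity estimates.}

\begin{abstract}
We show that local minimisers of strongly $\mathscr{A}$-quasiconvex integrals with an elliptic potential and $p$-growth are regular outside a set which is null for the Hausdorff gauge $r^n|\log r|^\gamma$, for all $\gamma<\min\{1,\frac1{p-1}\}$. No bound on the second derivatives of the integrand is assumed. The result is optimal up to the value of $\gamma$, and in particular the singular set can have Hausdorff dimension $n$. For integrands with controlled second derivatives, every dimension in $[0,n)$ occurs, already for Lipschitz minimisers of smooth strongly polyconvex integrals.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Minimisers of vectorial variational problems can have singularities. One therefore asks whether they are regular on a large open set, and how big the remaining set can be. For integrals that depend on a differential expression such as the symmetric gradient, the first question was settled by \textsc{Conti \& Gmeineder} \cite{CG}. This paper is about the second.

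Let $n\geq2$, let $V\cong\R^N$ and $W$ be finite dimensional real vector spaces, and let
\[
\A u=\sum_{j=1}^n\A_j\partial_ju,\qquad \A_j\in\mathscr L(V;W),
\]
be an operator of constant rank. It is \emph{elliptic} if $\A[\xi]=\sum_j\xi_j\A_j$ is injective for all $\xi\in\R^n\setminus\{0\}$. Let $\mathscr A$ be an annihilator of $\A$, that is, a homogeneous operator with constant coefficients such that $\ker\mathscr A[\xi]=\operatorname{im}\A[\xi]$ for $\xi\neq0$. A continuous $F\colon W\to\R$ is \emph{$\mathscr A$-quasiconvex} \cite{FM} if $\int_{(0,1)^n}F(z+\A\varphi)\,dx\geq F(z)$ for all $z\in W$ and $\varphi\in C_c^\infty((0,1)^n;V)$; see \cite[Sec.~1]{CG} for the equivalent formulation in terms of $\mathscr A$. We fix $1<p<\infty$, put $\br z=(1+|z|^2)^{1/2}$ and $V_p(z)=\br z^p-1$, and use the hypotheses of \cite{CG}:
\begin{enumerate}[label=(H\arabic*)]
\item $F\in C^2(W)$.
\item $|F(z)|\leq C\br z^p$ for some $C>0$ and all $z\in W$.
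\item $F-\ell V_p$ is $\mathscr A$-quasiconvex for some $\ell>0$.
\end{enumerate}
Let $\Omega\subset\R^n$ be open. A map $u\in L^p_\loc(\Omega;V)$ with $\A u\in L^p_\loc(\Omega;W)$ is a \emph{local minimiser} if
\[
\int_\omega F(\A u)\,dx\leq\int_\omega F(\A u+\A\varphi)\,dx\qquad\text{for all open }\omega\Subset\Omega\text{ and }\varphi\in C_c^\infty(\omega;V).
\]
Its \emph{singular set} $\Sigma_u$ is the complement in $\Omega$ of the largest open set on which $u$ is of class $C^{1,\alpha}_\loc$ for all $\alpha<1$.

\subsection{Singular sets and main results}
By \cite[Thm.~1.1]{CG}, under (H1)--(H3) all local minimisers satisfy $\mathscr L^n(\Sigma_u)=0$ if and only if $\A$ is elliptic. The proof is a reduction to the full gradient theory \cite{Ev,AF,CFM}. Partial continuity of $\A u$ for general constant rank operators was later obtained by \textsc{Li \& Rai\c t\u a} \cite{LR}, and for linear growth by \textsc{Irving, Li \& Rai\c t\u a} \cite{ILR}.

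More is known about $\Sigma_u$ if $\A=D$ and further assumptions are made. \textsc{Kristensen \& Mingione} \cite{KM} showed that the singular set of a Lipschitz minimiser is uniformly porous, and so has Hausdorff dimension less than $n$. Recently \textsc{De Filippis, Kristensen, Mingione \& Strong} \cite{DKMS} proved $\dim_{\mathscr H}\Sigma_u<n$ without the Lipschitz assumption, for $p\geq2$ and integrands with
\begin{equation}\label{eq:controlled}
|F''(z)|\leq C\br z^{p-2}.
\end{equation}
In the opposite direction, the examples for uniformly convex integrands \cite{SY,MS} have singular sets of codimension at least three. \textsc{Guerra \& Tione} \cite{GT} found a Lipschitz minimiser of a strongly polyconvex integral in the plane with one singular point, which gives codimension two for every $n$. As they point out, it has been a long-standing problem to improve the bound $\dim_{\mathscr H}\Sigma_u<n$ or to show that this is impossible.

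Our first result strengthens \cite[Thm.~1.1]{CG} under exactly its hypotheses. Let $\mathscr H^{n,\gamma}$ be the Hausdorff measure with gauge $r^n|\log r|^\gamma$.

\begin{theorem}[Partial regularity with a logarithmic gain]\label{thm:upper}
Let $\Omega\subset\R^n$ be open and bounded, and let $F$ satisfy {\rm(H1)--(H3)}. Then the following are equivalent:
\begin{enumerate}
\item $\A$ is elliptic.
\item Every local minimiser satisfies $\mathscr H^{n,\gamma}(\Sigma_u)=0$ for all $0<\gamma<\min\{1,\frac1{p-1}\}$.
\end{enumerate}
\end{theorem}

In view of \cite{DKMS} one might expect that the logarithm can be replaced by a power. Our second result shows that it cannot, and that the bounds of \cite{KM,DKMS} admit no improvement that is uniform in the integrand.

\begin{theorem}[Optimality]\label{thm:lower}
For every $n\geq2$ there are $N\in\mathbb N$ and $\gamma^*<\infty$ such that the following hold for $\A=D$, $W=\R^{N\times n}$ and every $1<p<\infty$.
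\begin{enumerate}
\item There are a smooth $F\geq0$ satisfying {\rm(H1)--(H3)} and a local minimiser $u\colon\R^n\to\R^N$ with $Du\in\mathrm{BMO}$ such that $\Sigma_u$ is compact and
\[
\mathscr H^{n,\gamma^*}(\Sigma_u)>0.
\]
In particular, $\dim_{\mathscr H}\Sigma_u=n$.
\item For every $s\in[0,n)$ there are a smooth $F\geq0$ satisfying {\rm(H1)--(H3)} and \eqref{eq:controlled}, and a Lipschitz local minimiser $u\colon\R^n\to\R^N$, such that $\Sigma_u$ is non-empty, compact and of Hausdorff dimension $s$. If $p=2$, then $F-\ell|\cdot|^2$ can be taken polyconvex.
\end{enumerate}
\end{theorem}

The optimal dimension bound is thus $\dim_{\mathscr H}\Sigma_u\leq n$ under (H1)--(H3), and $\dim_{\mathscr H}\Sigma_u<n$ in the settings of \cite{KM,DKMS}. We do not determine the critical exponent of the logarithm, and our $N$ is large.

The proof of Theorem~\ref{thm:upper} follows \cite{KM,DKMS} in combining a Caccioppoli inequality with the summability over scales of the distance of $u$ from affine maps. Without \eqref{eq:controlled} we only have a Caccioppoli inequality with an additive error, and this is the source of the logarithm.

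For Theorem~\ref{thm:lower} we construct $u$ first and then an integrand $F\geq0$ that vanishes on the range of $Du$. This scheme, with minors as the main tool, is also that of \cite{GT}, where the range is an explicit torus. The new ingredient is a rigidity criterion that applies to maps built on Cantor sets of arbitrarily large dimension, with a number of components that depends only on $n$. It rests on a vector field that vanishes on the Cantor set and has positive divergence elsewhere. Such a field cannot be periodic, and the criterion turns this obstruction into an estimate.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}. Section~\ref{sec:rigid} deals with rigid sets of matrices and with integrands vanishing on them, and Section~\ref{sec:cantor} contains the examples. In Section~\ref{sec:ext} we treat minimisers with bounded $\A u$.

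\section{Preliminary results}\label{sec:prelim}
\subsection{Basic notation}
We write $\M=\R^{N\times n}$ and $\Delta_hf=f(\cdot+h)-f$. For an open ball $B$, $tB$ is the concentric ball with $t$ times the radius, and $(f)_B$ is the mean of $f$ on $B$. We fix, on any euclidean space, a function $\chi\in C_c^\infty(B(0,2);[0,1])$ that equals one on $B(0,1)$. The constant $C$ may change from line to line.

A \emph{test field} is a map $w=D\varphi$ with $\varphi\in W^{1,\infty}_0((0,1)^n;\R^N)$. Integrals without a domain are over $(0,1)^n$. Put $\phi_a(t)=(a+t)^{p-2}t^2$. If $A\in\M$ and $w$ is bounded with $\int w=0$, then by \cite[Lem.~2.3]{CG}
\begin{equation}\label{eq:Vp}
\mathcal V(A,w):=\int\big(V_p(A+w)-V_p(A)\big)\simeq\int\phi_{\br A}(|w|),
\end{equation}
with constants depending only on $p$.

\subsection{Korn inequalities and reduction to full gradients}
The next lemma is \cite[Prop.~4.1]{CG}, applied to the $N$-function $\int_0^t\Psi(s)\,ds/s\simeq\Psi(t)$.

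\begin{lemma}\label{lem:korn}
Let $\A$ be elliptic and $1<p_1\leq p_2<\infty$. Suppose that $\Psi(0)=0$, and that on $(0,\infty)$ the function $\Psi(t)/t^{p_1}$ is positive and non-decreasing and $\Psi(t)/t^{p_2}$ is non-increasing. Then all compactly supported Lipschitz maps $\varphi$ satisfy
\[
\int_{\R^n}\Psi(|D\varphi|)\leq C(\A,p_1,p_2)\int_{\R^n}\Psi(|\A\varphi|).
\]
\end{lemma}

Write $\A u=\pi_\A(Du)$ with $\pi_\A\colon\M\to W$ linear, and set
\[
G=F\circ\pi_\A,\qquad q=\max\{p,2\},\qquad U(z)=\br z^{(p-q)/q}z.
\]
Thus $U(z)=z$ for $p\geq2$, and $|U(z)-U(z')|^2\simeq(\br z+\br{z'})^{p-2}|z-z'|^2$ for $p<2$.

\begin{lemma}\label{lem:reduction}
Let $\A$ be elliptic and let $F$ satisfy {\rm(H1)--(H3)}.
\begin{enumerate}
\item For all $A\in\M$, balls $B$ and $\varphi\in W_0^{1,p}(B;\R^N)$,
\[
\int_B|U(A+D\varphi)-U(A)|^q\leq C\int_B\big(G(A+D\varphi)-G(A)\big).
\]
\item For every $M$ there is $\varepsilon=\varepsilon(M,G)>0$ with the following property. If a local minimiser satisfies $\fint_B|Du|^p\leq M$ and $\fint_B|Du-(Du)_B|^p\leq\varepsilon$ on a ball $B\Subset\Omega$, then $\frac12B\cap\Sigma_u=\emptyset$.
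\end{enumerate}
\end{lemma}

Part (a) is shown in \cite[Sec.~4.2]{CG}. Part (b) is the $\varepsilon$-regularity statement proved in \cite{AF} for $p\geq2$ and in \cite{CFM} for $p<2$, applied to $G$. Note that local minimisers belong to $W^{1,p}_\loc$ by Lemma~\ref{lem:korn}, and are minimal under compactly supported $W^{1,p}$-variations by (H2).

\subsection{Truncation and interpolation}
For a test field $w$ let $\Theta(s)=s\int_{\{|w|>s\}}|w|$. The Lipschitz truncation \cite[Thm.~2.3]{DMS} and the weak type estimate for the maximal function give the following.

\begin{lemma}\label{lem:trunc}
There is $C_0=C_0(n,N)\geq1$ such that for every test field $w$ and $s>0$ there is a test field $w_s$ with $|w_s|\leq C_0s$ and $s^2\mathscr L^n(\{w_s\neq w\})\leq C_0\Theta(s)$.
\end{lemma}

For $v\in W^{1,p}(\R^n;\R^N)$ put $\beta_v(r)=\inf_g\{r^{-1}\|v-g\|_{L^p}+r\|g\|_{W^{2,p}}\}$. The classical embedding $W^{1,p}\hookrightarrow B^1_{p,q}=(L^p,W^{2,p})_{1/2,q}$ \cite[Thms.~6.2.4, 6.4.4]{BL} states that
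\begin{equation}\label{eq:besov}
\sum_{i\geq0}\beta_v(2^{-i})^q\leq C\|v\|_{W^{1,p}}^q.
\end{equation}

\section{Logarithmic differentiability and the proof of Theorem~\ref{thm:upper}}\label{sec:upper}
In this section $\A$ is elliptic, $F$ satisfies (H1)--(H3), and $B_R=B(0,R)$.

\subsection{An estimate for differences}
\begin{proposition}\label{prop:log}
Let $u$ be a local minimiser on $B_2$ with $\int_{B_2}|Du|^p\leq M$, and let $0\leq\sigma<\frac1{q-1}$. Then
\[
\|\Delta_hDu\|_{L^p(B_1)}^q+\int_{B_1}|\Delta_hU(Du)|^q\leq C(G,M,\sigma)\big|\log|h|\big|^{-\sigma}\qquad\text{for }0<|h|\leq\tfrac12.
\]
\end{proposition}

\begin{proof}
On any ball $B_R$ with $R+|h|<2$ we have $\|\Delta_hDu\|_{L^p}\leq C\|\Delta_hU(Du)\|_{L^q}$; for $p<2$ this is H\"older's inequality. So it suffices to estimate the second term.

\emph{Step 1: a Caccioppoli inequality.} Let $B$ be a ball of radius $r$ with $2B\Subset B_2$, let $a$ be affine with $Da=A$, and let $0<\delta\leq1$. We claim that
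\begin{equation}\label{eq:cacc}
\int_B|U(Du)-U(A)|^q\leq C\delta\int_{2B}\mathcal W,\qquad \mathcal W=1+|A|^p+|Du|^p+\frac{|u-a|^p}{(\delta r)^p}.
\end{equation}
Divide $2B\setminus B$ into $\lceil1/\delta\rceil$ annuli of equal width. One of them, $S$, satisfies $\int_S\mathcal W\leq\delta\int_{2B}\mathcal W$. Let $\varphi=\eta(u-a)$, where the cut-off function $\eta$ passes from $1$ to $0$ across $S$ and $|D\eta|\leq C/(\delta r)$. By Lemma~\ref{lem:reduction}(a) and minimality,
\[
\int_B|U(Du)-U(A)|^q\leq C\int_{2B}\big(G(A+D\varphi)-G(A)+G(Du-D\varphi)-G(Du)\big).
\]
The last integrand vanishes outside $S$, and by (H2) it is at most $C\mathcal W$ on $S$. This proves \eqref{eq:cacc}.

\emph{Step 2: iteration.} Say that $\sigma\geq0$ is \emph{attained} if for every $R<2$ and all large $k$
\[
\int_{B_R}|\Delta_hU(Du)|^q\leq Ck^{-\sigma}\qquad\text{whenever }|h|\leq2^{-k},
\]
with constants depending only on $G,M,R,\sigma$. Clearly $0$ is attained. We show that if $\sigma$ is attained, then so is $(\sigma+1)/q$. The iterates of this map converge to $1/(q-1)$, so the proposition follows.

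Fix $R<R'<2$. We may assume $(u)_{B_2}=0$. Let $v$ be the product of $u$ with a cut-off function that is compactly supported in $B_2$ and equals one on $B_{R'}$. Then $\|\Delta_hv\|_{W^{1,p}}\leq Ck^{-\sigma/q}$ for $|h|\leq2^{-k}$. The mollification $v_k$ of $v$ at scale $2^{-k}$ therefore satisfies $\|v-v_k\|_{W^{1,p}}\leq Ck^{-\sigma/q}$, and also $\|v_k\|_{W^{2,p}}\leq C2^k$. Applying \eqref{eq:besov} to $v-v_k$ we get
\[
\sum_{i=2k}^{3k}\beta_v(2^{-i})^q\leq Ck^{-\sigma}+C\sum_{i=2k}^{3k}2^{(k-i)q}\leq Ck^{-\sigma}.
\]
Put $\delta=k^{-(\sigma+1)/q}$. There are then $r\in[2^{-3k},2^{-2k}]$ and $g$ with $\|v-g\|_{L^p}+r^2\|D^2g\|_{L^p}\leq Cr\delta$.

Choose balls $B$ of radius $r$ such that the balls $\frac12B$ cover $B_R$ and the balls $2B\subset B_{R'}$ have bounded overlap. Poincar\'e's inequality for $g$ gives affine maps $a_B$ with $\sum_B\int_{2B}|u-a_B|^p\leq C(r\delta)^p$. Poincar\'e's inequality for $u$ gives
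\[
r^n|Da_B|^p\leq Cr^{-p}\int_{2B}|a_B-(u)_{2B}|^p\leq C\int_{2B}\big(|Du|^p+r^{-p}|u-a_B|^p\big).
\]
Hence the integrals $\int_{2B}\mathcal W$ in \eqref{eq:cacc} have bounded sum. For $|h|\leq2^{-3k-1}\leq r/2$ we conclude that
\[
\int_{B_R}|\Delta_hU(Du)|^q\leq C\sum_B\int_B|U(Du)-U(Da_B)|^q\leq C\delta.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
Singular points at which the averages of $|Du|^p$ stay bounded are handled by porosity, as in \cite{KM}. The other points are handled by a maximal function estimate.

\begin{lemma}\label{lem:porous}
For every $M$ there is $\kappa=\kappa(M,G)>0$ such that if $u$ is a local minimiser, $2B\subset\Omega$ and $\fint_{2B}|Du|^p\leq M$, then $B\setminus\Sigma_u$ contains a ball with $\kappa$ times the radius of $B$.
\end{lemma}
\begin{proof}
By scaling let $B=B_1$. Cover $B_{1/2}$ with bounded overlap by balls $B'\subset B_1$ of small radius $\rho$. We have $\sum_{B'}\int_{B'}|Du|^p\leq CM$ and
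\[
\sum_{B'}\int_{B'}|Du-(Du)_{B'}|^p\leq C\sup_{|h|\leq2\rho}\|\Delta_hDu\|^p_{L^p(B_1)}.
\]
By Proposition~\ref{prop:log} the right-hand side tends to zero with $\rho$, at a rate depending only on $M$ and $G$. There are at least $\rho^{-n}/C$ balls. So for some $\rho=\rho(M,G)$, Chebyshev's inequality yields one to which Lemma~\ref{lem:reduction}(b) applies with $CM$ in place of $M$.
\end{proof}

\begin{lemma}\label{lem:maximal}
Let $f\in L^q(\R^n)$ have compact support and satisfy $\|\Delta_hf\|_{L^q}^q\leq C|\log|h||^{-\sigma}$ for small $h$. If $0<\gamma<\sigma$, then $\sup_{r>0}\fint_{B(x,r)}|f|^q<\infty$ for $\mathscr H^{n,\gamma}$-almost every $x$.
\end{lemma}
\begin{proof}
Let $f_j$ be obtained by averaging $f$ over the dyadic cubes of side $r_j=2^{-2^j}$, and let $g_j=f_{j+1}-f_j$. Then $\|g_j\|_{L^q}^q\leq C2^{-j\sigma}$, and $f=f_1+\sum_{j\geq1}g_j$ in $L^q$. Let $N_j$ be the set where $\sup_r\fint_{B(x,r)}|g_j|^q>j^{-2q}$. Since $g_j$ is constant on cubes of side $r_{j+1}$, each $x\in N_j$ is the centre of a ball of radius $r\geq r_{j+1}$ with $r^n\leq Cj^{2q}\int_{B(x,r)}|g_j|^q$. By Vitali's lemma, for large $j$ the set $N_j$ is covered by balls whose radii $\rho_i$ satisfy
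\[
\sum_i\rho_i^n|\log\rho_i|^\gamma\leq Cj^{2q}2^{j(\gamma-\sigma)}.
\]
This is summable in $j$, so $\mathscr H^{n,\gamma}(\limsup_jN_j)=0$. At every other point the claim follows from Minkowski's inequality, because $f_1$ and each $g_j$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Sets that are null for $\mathscr H^{n,\gamma}$ are Lebesgue null, so (b) implies (a) by \cite[Thm.~1.1]{CG}. Assume (a). For $M\in\mathbb N$ let $\Sigma^M$ be the set of $x\in\Sigma_u$ with $B(x,2/M)\subset\Omega$ and $\fint_{B(x,2r)}|Du|^p\leq M$ for all $r\leq1/M$. By Lemma~\ref{lem:porous} there is an integer $b$ such that every small $b$-adic cube has a subcube of the next generation that misses $\Sigma^M$. Hence $\dim_{\mathscr H}\Sigma^M\leq\log(b^n-1)/\log b<n$, and $\mathscr H^{n,\gamma}(\Sigma^M)=0$.

At the remaining points of $\Sigma_u$ the averages of $|U(Du)|^q$ on small balls are unbounded. These points form an $\mathscr H^{n,\gamma}$-null set for $\gamma<1/(q-1)$, by Proposition~\ref{prop:log} and Lemma~\ref{lem:maximal} applied to cut-offs of $U(Du)$. Since $1/(q-1)=\min\{1,1/(p-1)\}$, this is (b).
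\end{proof}

\section{Rigid sets and strongly quasiconvex integrands}\label{sec:rigid}
From now on $N$ is a multiple of $n$, and a matrix in $\M$ is a column of $n\times n$ blocks. Let $\II\in\M$ have the identity $I$ as its last block and zeros elsewhere. Let $L=\R\II$, and let $\pi$ be the orthogonal projection onto $L^\perp$. As $L$ contains no matrix of rank one, the operator $\pi D$ is elliptic. We call a non-empty set $K\subset\M$ \emph{$\Lambda$-rigid} if
\begin{equation}\label{eq:rigid}
\int|w|^2\leq\Lambda\int\dist^2(A+w,K)\qquad\text{for all $A\in\M$ and all test fields $w$.}
\end{equation}
This property passes to non-empty subsets and to the closure.

\subsection{A rigidity criterion}
A \emph{null form} is a linear combination of $2\times2$ minors. Test fields satisfy
\begin{equation}\label{eq:null}
\int w=0\qquad\text{and}\qquad\int\nu(w)=0\quad\text{for every null form }\nu,
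\end{equation}
and consequently $\int\nu(A+w)=\nu(A)$. The following argument is a quantitative use of these commutation relations, in the tradition of compensated compactness \cite{Ta}. For $n\times n$ matrices put
\[
[a,b]=\frac{\tr a\,\tr b-\tr(ab)}{n-1},\qquad\text{so that }[a,I]=\tr a.
\]
Evaluated on two blocks of $z$, equal or not, this is a null form. If $\tr y=0$, then $[tI+y,tI+y]=nt^2-\tr(y^2)/(n-1)$. Applying this to the last block shows that \eqref{eq:null} implies
\begin{equation}\label{eq:korn2}
\int|w|^2\leq2\int|\pi w|^2.
\end{equation}

For each $c$ in a finite index set, fix two sets of rows outside the last block. Let $\mathsf a_cz$ and $\mathsf b_cz$ arise from $z$ by keeping the first or the second set and replacing all other rows by zero. Fix also null forms $\omega_c,\sigma_c,\nu_c$ that do not involve the last block, such that $\omega_c(z)=\omega_c(\mathsf a_cz)$, and $\sigma_c(z)=0$ whenever $\mathsf b_cz=0$.

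\begin{proposition}\label{prop:criterion}
Let $\Lambda\geq1$ and $0\in K_c\subset K\subset L^\perp$. Suppose that for all $z\in K$ and all $c$:
\begin{enumerate}[label={\rm(R\arabic*)}]
\item $|z|^2\leq\Lambda\sum_{c'}\omega_{c'}(z)$;
\item $\mathsf a_cz=0$ or $\mathsf b_cz=0$;
\item $\sigma_c(z)\geq0$, and $|z|^2\leq\Lambda\sigma_c(z)$ if $z\notin K_c$;
\item $|z-z'|^2\leq\Lambda\nu_c(z-z')$ if $z,z'\in K_c$.
\end{enumerate}
Then $K+L$ is $C\Lambda^{10}$-rigid, where $C$ depends only on the fixed data. The estimate holds for all bounded measurable $w$ that satisfy \eqref{eq:null}.
\end{proposition}

\begin{proof}
Norms are taken in $L^2((0,1)^n)$. We may assume $A\in L^\perp$. Put $Z=A+\pi w$, let $Y$ be any bounded measurable map into $K$, and write
\[
s=\|Z\|,\qquad v=\|Z-A\|,\qquad e=\|Z-Y\|.
\]
By \eqref{eq:korn2} it suffices to prove $v\leq C\Lambda^5e$. Since $v\leq s$, we may assume that $s>0$ and $e\leq s/(C_1\Lambda)$ for a large constant $C_1$. Every null form $\nu$ that does not involve the last block satisfies $\int\nu(Z)=\nu(A)$, and hence
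\begin{equation}\label{eq:almost}
\Big|\nu(A)-\int\nu(Y)\Big|\leq C|\nu|\,se.
\end{equation}

\emph{Step 1: choice of $c$.} By (R1) and \eqref{eq:almost}, $\sum_c\omega_c(A)\geq s^2/(8\Lambda)$. So there are $c$ and two rows $A^1,A^2$ of $\mathsf a_cA$ with $|A^1\wedge A^2|\geq s^2/(C\Lambda)$. We fix them and drop the index $c$ from $\mathsf b_c,\sigma_c,\nu_c$. For $\xi\in\R^n$ we have $|\xi||A^1\wedge A^2|\leq|A^1||A^2\wedge\xi|+|A^2||A^1\wedge\xi|$. Let $\mathsf W(z,z')$ be the list of all wedge products of one of the two selected rows of $z$ with a row of $z'$. As $|A|\leq s$, we obtain
\begin{equation}\label{eq:inj}
s|\mathsf bz|\leq C\Lambda|\mathsf W(A,\mathsf bz)|\qquad\text{for all }z\in\M.
\end{equation}
The components of $\mathsf W(z,\mathsf bz)$ are null forms, and they vanish on $K$ by (R2). So \eqref{eq:almost} and \eqref{eq:inj} give $|\mathsf bA|\leq C\Lambda e$.

\emph{Step 2: $Y$ is concentrated on $K_c$.} Write $\sigma(z)=\mathsf S(z,\mathsf bz)$ with $\mathsf S$ bilinear. By \eqref{eq:inj} there is a linear functional $\mathsf l$ with $|\mathsf l|\leq C\Lambda$ and $\mathsf S(A,\mathsf bz)=\mathsf l(\mathsf W(A,\mathsf bz))$ for all $z$. Put $\mathsf T=\mathsf S-\mathsf l\circ\mathsf W$, a bilinear form of norm at most $C\Lambda$. Then
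\[
\tilde\sigma(z):=\mathsf T(z,\mathsf bz)=\mathsf T(z-A,\mathsf bz)
\]
is a null form that does not involve the last block, vanishes at $A$, and equals $\sigma$ on $K$. Thus $\int\tilde\sigma(Z)=0$ and
\[
\int\sigma(Y)=\int\big(\mathsf T(Y-Z,\mathsf bY)+\mathsf T(Z-A,\mathsf b(Y-Z))\big)\leq C\Lambda e(\|\mathsf bY\|+v)\leq C\Lambda^2e(v+e),
\]
because $\|\mathsf bY\|\leq e+v+|\mathsf bA|$. Let $Y'=Y$ where $Y\in K_c$, and $Y'=0$ elsewhere. By (R3), $e':=\|Z-Y'\|$ satisfies $e'^2\leq C\Lambda^3e(v+e)$.

\emph{Step 3: conclusion.} We have $\iint\nu(Z(x)-Z(y))\,dx\,dy=0$. Therefore (R4) gives
\[
\iint|Y'(x)-Y'(y)|^2\leq\Lambda\iint\nu(Y'(x)-Y'(y))\leq C\Lambda e'(v+e').
\]
Since $\iint|Z(x)-Z(y)|^2=2v^2$, it follows that $v\leq C\Lambda e'$. So $v^2\leq C\Lambda^5e(v+e)$, and $v\leq C\Lambda^5e$.
\end{proof}

\subsection{From rigidity to integrands}
We consider functions $H\colon\M\to[0,\infty)$ with the following properties, for some $C$.
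\begin{enumerate}[label=(D\arabic*)]
\item For all $z,z'$ and $|h|\leq1$ we have $H(z)\geq C^{-1}|\pi z|^2-C$ and
\[
|H(z)-H(z')|\leq C(\br z+\br{z'})|z-z'|,\qquad H(z+h)+H(z-h)-2H(z)\leq C|h|^{3/2}.
\]
\item $\int|w|^2\leq C\int H(A+w)$ for all $A$ and all test fields $w$.
\end{enumerate}
If $\pi K$ is bounded, then $\dist^2(\cdot,K)$ satisfies (D1), because $\dist^2(z,K)-|z|^2$ is concave. The use of truncation and relaxation to build quasiconvex functions with prescribed zeros goes back to \textsc{Zhang} \cite{Zh}. The differentiability argument below is that of \textsc{Ball, Kirchheim \& Kristensen} \cite{BKK}.

\begin{proposition}\label{prop:integrand}
Let $H$ satisfy {\rm(D1), (D2)}, vanish on a closed set $K_0$ and be smooth near $K_0$. For each $1<p<\infty$ there is a smooth $F\geq0$ that vanishes on $K_0$ and satisfies {\rm(H1)--(H3)} with $\A=D$. If $K_0$ is bounded, we can also achieve \eqref{eq:controlled}. If $p=2$ and {\rm(D2)} holds for all bounded $w$ satisfying \eqref{eq:null}, we can also achieve that $F-\ell|\cdot|^2$ is polyconvex.
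\end{proposition}

\begin{proof}
Put $H_p(z)=\br z^{p-2}H(z)$.

\emph{Step 1: change of exponent.} Let $a=\br A$, let $w$ be a test field, and let $\mathcal E=\int H_p(A+w)$. We claim that
\begin{equation}\label{eq:prigid}
\int\phi_a(|w|)\leq C\mathcal E.
\end{equation}
Let $\Psi$ be as in Lemma~\ref{lem:korn} with $p_1=\min\{p,2\}$ and $p_2=p+2$, and suppose that $\Psi(t)\leq C_\Psi t^p$ for $t\geq a$. In the inequality $\int\Psi(|w|)\leq C\int\Psi(|\pi w|)$, the set where $|\pi w|\leq\eta|w|$ can be absorbed for a small fixed $\eta$. Where $|\pi w|>\eta|w|$ and $|w|>C_1a$, with $C_1$ large and fixed, (D1) gives $|w|^p\leq CH_p(A+w)$. Hence
\begin{equation}\label{eq:Psi}
\int\Psi(|w|)\leq CC_\Psi\mathcal E+C\int_{\{|w|\leq C_1a\}}\Psi(|w|).
\end{equation}
Let $S=a^{p-2}\int_{\{|w|\leq C_1a\}}|w|^2$. The choice $\Psi=\phi_a$ gives $\int\phi_a(|w|)\leq C\mathcal E+CS$. Next let $s=Ma$ with $M\geq C_1$, and take $\Psi(t)=a^{p-2}s^2\min\{(t/s)^{p+2},(t/s)^p\}$. Then \eqref{eq:Psi} gives
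\[
a^{p-2}\Theta(s)\leq CM^{2-p}\mathcal E+CM^{-p}S.
\]
On the other hand, (D2) for the truncation $w_s$, together with $H(A+w_s)\leq Cs^2$, gives
\[
S\leq Ca^{p-2}\int_{\{|w|\leq C_0s\}}H(A+w)+Ca^{p-2}\Theta(s).
\]
Fixing $M$ large, we arrive at
\[
\int\phi_a(|w|)\leq C\mathcal E+C\int_{\{|w|\leq C_0Ma\}}a^{p-2}H(A+w).
\]
Let $0<\eta'<\frac12$. Where $\br{A+w}\geq\eta'a$, the last integrand is at most $C(\eta')H_p(A+w)$. Elsewhere $|w|\geq a/2$, and it is at most $C\eta'^2a^p\leq C\eta'^2\phi_a(|w|)$. This is absorbed for small $\eta'$, which proves \eqref{eq:prigid}.

\emph{Step 2: relaxation.} By \eqref{eq:Vp} and \eqref{eq:prigid} there is $\ell>0$ with $4\ell\mathcal V(A,w)\leq\int H_p(A+w)$. Put $f=H_p-2\ell V_p$ and $g(A)=\inf_w\int f(A+w)$, the infimum being over test fields. Since
\begin{equation}\label{eq:relax}
\int f(A+w)+2\ell V_p(A)=\int H_p(A+w)-2\ell\mathcal V(A,w)\geq2\ell\mathcal V(A,w),
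\end{equation}
we have $0\leq g+2\ell V_p\leq H_p$. In particular $g$ is finite, and so it is quasiconvex by Dacorogna's formula \cite[Thm.~4.5]{Mu}. It is thus separately convex, and by its growth its local Lipschitz constant at $z$ is at most $C\br z^{p-1}$.

The function $g$ is of class $C^1$. Indeed, by \eqref{eq:relax} almost optimal fields at $A$ are bounded in $L^p$, locally uniformly in $A$. By (D1), $f(z+h)+f(z-h)-2f(z)\leq C\br z^p|h|^{3/2}$ for $|h|\leq1$. Using the same field at $A$ and at $A\pm h$ gives $g(A+h)+g(A-h)-2g(A)\leq C|h|^{3/2}$, locally uniformly. By separate convexity, the partial derivatives of $g$ therefore exist and are locally uniform limits of difference quotients.

Moreover $g=f$ near each $A_0\in K_0$. To see this, let $R_A(z)=f(A+z)-f(A)-f'(A)z$ for $A$ near $A_0$. As $H_p(A_0)=0$, \eqref{eq:relax} gives $\int R_{A_0}(w)\geq C(A_0)^{-1}\int\phi_1(|w|)$. Also
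\[
\sup_{z\neq0}\frac{|R_A(z)-R_{A_0}(z)|}{\phi_1(|z|)}\to0\qquad\text{as }A\to A_0.
\]
For small $z$ this follows from the smoothness of $f$ near $A_0$, and for the other $z$ from the Lipschitz bound in (D1). So $\int R_A(w)\geq0$ for all test fields if $A$ is close to $A_0$, which means $g(A)=f(A)$.

\emph{Step 3: smoothing.} Take a locally finite partition of unity $(\chi_i)_{i\geq1}\subset C_c^\infty(\M)$ such that each $\operatorname{supp}\chi_i$ either lies in the open set where $g$ is smooth or misses $K_0$. In the first case put $g_i=g$. Otherwise let $g_i$ be a radial mollification of $g$ at a scale $\eta_i\leq1$. Each $g_i$ is quasiconvex, and $g_i\geq g$ by separate convexity. Put $e_i=g_i-g$ and
\[
F=2\ell V_p+\sum_i\chi_ig_i.
\]
Then $F$ is smooth, non-negative and zero on $K_0$, and (H2) holds. For $A,z\in\M$,
\[
\sum_i\chi_i(A+z)g_i(A+z)=\sum_i\chi_i(A)g_i(A+z)+\sum_i\big(\chi_i(A+z)-\chi_i(A)\big)e_i(A+z).
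\]
The first sum on the right is quasiconvex in $z$. Given $\delta>0$, we can choose $\eta_i$ so small that
\[
\big|\big(\chi_i(A+z)-\chi_i(A)\big)e_i(A+z)-e_i(A)\chi_i'(A)z\big|\leq2^{-i}\delta\,\phi_{\br A}(|z|)\qquad\text{for all }A,z.
\]
Indeed, the left-hand side vanishes unless $A$ or $A+z$ lies in $\operatorname{supp}\chi_i$. If $|z|\leq1$, use that $e_i\to0$ in $C^1_\loc$ as $\eta_i\to0$. If $|z|\geq1$, use that $\br A+\br{A+z}\leq C_i|z|$ and $|e_i|\leq C\eta_i\br{\cdot}^{p-1}$. Now insert a test field for $z$ and integrate. For small $\delta$, \eqref{eq:Vp} gives $\int F(A+w)-F(A)\geq\ell\mathcal V(A,w)$, which is (H3).

\emph{Step 4: bounded $K_0$.} Let $\mathsf m$ be a radial mollification of $\max\colon\R^2\to\R$ that equals $\max\{s,t\}$ for $|s-t|\geq1$. It is convex and non-decreasing in each variable, and $\mathsf m(s+r,t+r)=\mathsf m(s,t)+r$. Choose $b\geq\ell$ with $bV_p-F\to\infty$ at infinity, and $b'$ with $bV_p-b'\leq-1$ on $K_0$. The function $\tilde F=\mathsf m(F,bV_p-b')$ is smooth, non-negative and zero on $K_0$. It equals $bV_p-b'$ outside a ball, so \eqref{eq:controlled} holds. Finally $\tilde F-\ell V_p=\mathsf m(F-\ell V_p,(b-\ell)V_p-b')$ is quasiconvex by Jensen's inequality.

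\emph{Step 5: polyconvexity.} Let $p=2$, so that Step~1 is not needed. In Steps 2--4, replace test fields by bounded measurable $w$ whose minors of all orders have integral zero. A function is polyconvex exactly if it satisfies Jensen's inequality for this class \cite[Thm.~5.6]{Da}. Let $\mathbf M$ denote the vector of all minors. Then $g=\hat g\circ\mathbf M$, where $\hat g(X)$ is the infimum of $\int f(Z)$ over bounded $Z$ with $\int\mathbf M(Z)=X$. The function $\hat g$ is convex. It is less than $+\infty$ everywhere, because the convex hull of $\mathbf M(\M)$ is the whole space, and it is finite on $\mathbf M(\M)$. So $\hat g$ is finite and $g$ is polyconvex. The rest is unchanged.
\end{proof}

\subsection{Gluing rigid sets}
For Theorem~\ref{thm:lower}(a) we need a set whose rigidity constant deteriorates in a sequence of very small balls. We first show that \eqref{eq:rigid} tolerates slowly varying weights. The device of integrating over the truncation level is due to \textsc{Lewis} \cite{Le}.

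\begin{lemma}\label{lem:weights}
Let $g\colon\M\to[0,\infty)$ be $1$-Lipschitz with $g(0)=0$, and suppose that $\int|w|^2\leq\Lambda_0\int g(w)^2$ for all test fields. There are $\kappa\in(0,\frac12]$ and $C$, depending only on $n,N,\Lambda_0$, such that for all $\delta>0$ and all test fields
\[
\int|w|^2\varpi(|w|)\leq C\int g(w)^2\varpi(|w|),\qquad\text{where }\varpi(t)=\min\{t/\delta,\delta/t\}^\kappa.
\]
\end{lemma}
\begin{proof}
Let $M\geq8C_0$ and $\kappa=1/\log M$. Apply the hypothesis to $w'=w_{Ms}-w_s$, and let $E_s=\{w_s\neq w\}$. On $E_{Ms}$ we have $|w'|\leq2C_0Ms$. Outside $E_s\cup E_{Ms}$ we have $w'=0$. On $E_s\setminus E_{Ms}$ we have $|w'-w|\leq C_0s$ and $|w|\leq C_0Ms$. Using $g(w)\leq|w|$ and Lemma~\ref{lem:trunc}, we obtain
\[
\int_{\{2C_0s<|w|\leq Ms\}}|w|^2\leq C\int_{\{s<|w|\leq C_0Ms\}}g(w)^2+C\Theta(s)+C\Theta(Ms),
\]
with $C$ independent of $M$. Integrate against $\varpi(s)\,ds/s$ over $(0,\infty)$. The weight $\varpi$ changes by at most a factor $e^2$ when its argument changes by at most a factor $C_0M$. Also $\int_0^t\varpi\leq2t\varpi(t)$. Therefore
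\[
\log\frac M{2C_0}\int|w|^2\varpi(|w|)\leq C\log(C_0M)\int g(w)^2\varpi(|w|)+C\int|w|^2\varpi(|w|),
\]
and the last term is absorbed for large $M$.
\end{proof}

\begin{proposition}\label{prop:glue}
For every $\Lambda_0$ there is $C_*=C_*(n,N,\Lambda_0)$ with the following property. Let $K_*\supset L$ be $\Lambda_0$-rigid, and let $K$ be closed with $\pi K$ bounded. For $j\geq0$ let $\Lambda_j\geq C_*$ and $0<\varepsilon_j\leq\Lambda_j^{-C_*}$. Suppose that
\begin{enumerate}
\item $K\setminus K_*\subset\bigcup_j\overline B(j\II,\varepsilon_j)$, and each of these balls meets $K$;
\item $K\cap B(j\II,\frac12)$ is $\Lambda_j$-rigid for each $j$.
\end{enumerate}
Then the following function satisfies {\rm(D1)} and {\rm(D2)}:
\[
H(z)=\Big(1+\sum_j\Lambda_j\chi\big(\Lambda_j^2(z-j\II)\big)\Big)\dist^2(z,K).
\]
\end{proposition}

\begin{proof}
Write $d=\dist(\cdot,K)$ and $d_*=\dist(\cdot,K_*)$. The terms $H_j=\Lambda_j\chi(\Lambda_j^2(\cdot-j\II))d^2$ have disjoint supports, on which $d\leq3\Lambda_j^{-2}$. So $H_j$ is $C\Lambda_j^{-1}$-Lipschitz and semiconcave with constant $C\Lambda_j$. Its second differences are at most $C\min\{\Lambda_j^{-1}|h|,\Lambda_j|h|^2\}\leq C|h|^{3/2}$. This gives (D1).

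In the proof of (D2) all constants depend only on $n,N,\Lambda_0$, and $C_*$ is chosen last. By (a), $d_*\leq2d$ outside the balls $B(i\II,2\varepsilon_i)$, while $d_*\leq2\varepsilon_i$ on the $i$-th ball. Fix a small $\eta>0$ and put $C_1=2+2/\eta$. If $|A-i\II|\geq C_1\varepsilon_i$ and $A+w\in B(i\II,2\varepsilon_i)$, then $2\varepsilon_i\leq\eta|w|$. So if $|A-i\II|\geq C_1\varepsilon_i$ for all $i$, then $d_*(A+w)\leq2d(A+w)+\eta|w|$, and (D2) follows from the rigidity of $K_*$.

Otherwise $|A-j\II|<C_1\varepsilon_j$ for exactly one $j$. Write $\varepsilon=\varepsilon_j$ and $\Lambda=\Lambda_j$, and abbreviate $d(A+w)$ to $d$. The function $g(z)=d_*(j\II+z)$ satisfies the hypotheses of Lemma~\ref{lem:weights}. We have $g(w)\leq|w|$ and $g(w)\leq2d+\eta|w|+(C_1+2)\varepsilon$. With $C_2=(C_1+2)/\eta$ this gives
\[
g(w)\leq2d+2\eta|w|+|w|\mathbf 1_{\{|w|\leq C_2\varepsilon\}}.
\]
Let $S=\int_{\{|w|\leq C_2\varepsilon\}}|w|^2$ and $\delta=\Lambda^{-2-1/\kappa}$. If $\eta$ is small enough, the rigidity of $K_*$ and Lemma~\ref{lem:weights} yield
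\begin{align}
\int|w|^2&\leq C\int d^2+CS,\label{eq:glue1}\\
\Theta(\delta)\leq\int|w|^2\varpi(|w|)&\leq C\int d^2\varpi(|w|)+C(\varepsilon/\delta)^\kappa S.\label{eq:glue2}
\end{align}
For large $C_*$ we have $C_2\varepsilon\leq\delta$ and $(\varepsilon/\delta)^\kappa\leq\Lambda^{-2}$. The field $A+w_\delta$ stays within $C\delta$ of $j\II$, so its nearest points in $K$ lie in $B(j\II,\frac12)$, at distance at most $C\delta$. Applying (b) to $w_\delta$ gives
\[
S\leq\Lambda\int_{\{|w|\leq C_0\delta\}}d^2+C\Lambda\Theta(\delta).
\]
We insert \eqref{eq:glue2}. Since $\Lambda\geq C_*$, the term $C\Lambda^{-1}S$ is absorbed, and
\[
S\leq C\int\Lambda\min\{1,(\delta/|w|)^\kappa\}\,d^2.
\]
Where $|w|\geq\frac12\Lambda^{-2}$, the factor in front of $d^2$ is at most $2$. Elsewhere $|A+w-j\II|\leq\Lambda^{-2}$, and so $\Lambda d^2\leq H(A+w)$. Thus $S\leq C\int H(A+w)$, and \eqref{eq:glue1} gives (D2).
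\end{proof}

\section{Cantor sets and the proof of Theorem~\ref{thm:lower}}\label{sec:cantor}
Unless stated otherwise, constants in this section depend only on $n$.

\subsection{Cubes and balls}
A \emph{programme} is a sequence $(T_k)_{k\in\mathbb Z}$ of positive integers with $T_k=1$ for $k<0$. The level $k$ is called \emph{neutral}, \emph{rising}, \emph{falling} or \emph{marked} if $T_k=1,2,3$ or $4$, respectively, and \emph{branching} if $T_k\geq5$. Let $\lambda=\lambda(n)\in(1,2)$ be a number that is fixed below. Define \emph{amplitudes} by $\mu_k=1$ for $k\leq0$ and
\[
\mu_{k+1}=\lambda\mu_k\ \text{ if $k$ is rising},\qquad\mu_{k+1}=\lambda^{-1}\mu_k\ \text{ if $k$ is falling},\qquad\mu_{k+1}=\mu_k\ \text{ otherwise}.
\]
We always require:
\begin{enumerate}[label=(P\arabic*)]
\item If $T_k\in\{2,3,4\}$, then $T_i\leq4$ for $|i-k|\leq10$.
\item $\mu_k=1$ at all marked levels, and for infinitely many $k>0$.
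\end{enumerate}

For $k\leq0$ there is one cube of level $k$, the closed cube of side $r_k=2^{-k}$ centred at the origin. Let $Q$ be a cube of level $k$, with side $r_k$ and centre $x_Q$. If $k$ is not branching, then $Q$ has one child, the concentric cube of half the side. If $k$ is branching, we bisect $Q$ into $2^n$ cubes and shrink each about its centre by the factor $1-1/T_k$; these are the children. Children have level $k+1$, and $\frac25\leq r_{k+1}/r_k\leq\frac12$. Let $E_k$ be the union of the cubes of level $k$, and let
\[
E=\bigcap_kE_k.
\]
The cubes form a tree in which $Q$ is adjacent to its children and to its parent $\hat Q$. We put $\mu_Q=\mu_k$ and $\zeta_Q(x)=(x-x_Q)/r_k$.

Each child of $Q$ has distance at least $g_k=r_k/(4T_k)$ from $\partial Q$ and from its siblings. The \emph{shell} $Y_Q$ is $Q$ minus the interiors of its children. The shells cover $\R^n\setminus E$. Put
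\[
\varrho_k=\tfrac1{100}\min\{g_{k-1},g_k,g_{k+1}\},\qquad Y_Q^*=\{x:\dist(x,Y_Q)<10\varrho_k\}.
\]
The shell $Y_Q$ has distance at least $100\varrho_k$ from $E$, and from the shell of every cube that is neither $Q$ nor adjacent to $Q$. Hence
\begin{equation}\label{eq:disjoint}
Y_Q^*\cap E=\emptyset,\qquad Y_Q^*\cap Y_{Q'}^*=\emptyset\ \text{ unless $Q$ and $Q'$ are equal or adjacent.}
\end{equation}

The \emph{balls of $Q$} are the balls $B=B(y,\varrho_k)$ with $y\in x_Q+\frac{\varrho_k}n\mathbb Z^n$ and $\dist(y,Y_Q)\leq\varrho_k$. The balls $\frac12B$ cover $Y_Q$, and $8B\subset Y_Q^*$. The \emph{colour} of $B$ consists of the parity of $k$ and the class of $n(y-x_Q)/\varrho_k$ modulo $20n$. There are $m=2(20n)^n$ colours. By \eqref{eq:disjoint}, the balls $8B$ of one colour are pairwise disjoint. For any ball $B=B(y,\varrho)$ let $\chi_B=\chi((\cdot-y)/\varrho)$. The functions
\[
\theta_B=\chi_{B/2}\Big/\sum_{B'}\chi_{B'/2}\in C_c^\infty(B),
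\]
where $B$ and $B'$ range over the balls of all cubes, form a partition of unity on $\R^n\setminus E$. Below, $\sum_{Q,B}$ runs over all cubes $Q$ and all balls $B$ of $Q$, and $\sum^{c}$ is the same sum restricted to balls of colour $c$.

\subsection{Fields with positive divergence}
On $\R^n\setminus E$ put $P=\sum_{Q,B}\theta_Bx_Q$ and $\mu=\sum_{Q,B}\theta_B\mu_Q$. By \eqref{eq:disjoint}, at most two cubes contribute near any point. So $DP$ has rank at most one, and $[DP,DP]=0$. For smooth vector fields $f,g$ we have $\di(f\di g-Dg\,f)=(n-1)[Df,Dg]$. With $f=x-P$ and $g=x+P$, the field $v_0=(f\di g-Dg\,f)/(n-1)$ therefore satisfies
\[
\di v_0=[I-DP,I+DP]=n.
\]
Let $v=\mu^2v_0$. If $D\mu\neq0$ at a point of $Y_Q^*$, with $Q$ of level $k$, then $k-1$ or $k$ is rising or falling. By (P1) we then have $|v_0|\leq Cr_k$ and $|D\mu|\leq C(\lambda-1)\mu/r_k$ at that point. We fix $\lambda$ so close to $1$ that
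\begin{equation}\label{eq:div}
\di v=n\mu^2+2\mu\,D\mu\cdot v_0\geq\mu^2\qquad\text{on }\R^n\setminus E.
\end{equation}

Next we divert $v$ around the balls of a colour $c$. Let $\varsigma$ be smooth and non-decreasing, with $\varsigma=0$ on $[0,2]$ and $\varsigma=1$ on $[3,\infty)$. For each ball $B=B(y,\varrho)$ of colour $c$ put $\Phi_c(x)=y+\varsigma(|x-y|/\varrho)(x-y)$ on $3B$, and let $\Phi_c(x)=x$ elsewhere. Then $\Phi_c$ is smooth on $\R^n\setminus E$, maps each $3B$ into itself, and satisfies $\det D\Phi_c\geq0$. By Piola's identity, $v_c=\operatorname{adj}(D\Phi_c)\,v\circ\Phi_c$ has divergence $\det D\Phi_c\,(\di v)\circ\Phi_c$. Hence, with $B$ ranging over the balls of colour $c$,
\begin{equation}\label{eq:vc}
\di v_c\geq0,\qquad v_c=0\ \text{ on }\bigcup2B,\qquad\di v_c=\di v\ \text{ outside }\bigcup3B.
\end{equation}

\subsection{Labels and the map $u$}
We attach to each cube a label in $\R^2$ that records the geometry around it. This will allow us to verify (R4). For $l\in\mathbb N$ let $S_l\colon\R\to\R$ be the increasing affine map that takes $[0,1]$ onto $[\frac1{2l+1},\frac1{2l}]$. For $Q$ of level $k$, let $\iota_Q\in\{0,\dots,2^n-1\}$ be its position in $\hat Q$, with $\iota_Q=0$ for an only child, and let $e_Q=2^nT_{k-1}+\iota_Q$. A \emph{labelling} is a family $\mathbf t=(t_Q)$ of points $t_Q=(t_Q^-,t_Q^+)\in\R^2$ such that
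\[
t_Q^-=S_{e_Q}(t^-_{\hat Q}),\qquad t_{\hat Q}^+=S_{T_{k-1}}(t_Q^+)\qquad\text{for all $k$ and all $Q$ of level $k$.}
\]
Any value at one cube extends to a unique labelling. Since the $S_l$ are uniform contractions, there is also a unique labelling with all labels in $[0,1]^2$. We call it \emph{standard}.

Given a labelling, put $X_Q(x)=(1,t_Q,\zeta_Q(x))\in\R^{n+3}$. For colours $c,c'$ and $1\leq i\leq n+3$, define $\R^n$-valued maps on $\R^n\setminus E$ by
\begin{align*}
\xi_c&=\sum\nolimits^{c}\mu_Q\chi_B\,(x-x_Q),&\alpha_c&=\sum\nolimits^{c}\mu_Q^{-1}\theta_B\,v,\\
\psi_c^i&=\sum\nolimits^{c}\mu_Q\chi_{4B}X_Q^i\,(x-x_Q),&\beta_{cc'}&=\sum\nolimits^{c'}\mu_Q^{-1}\theta_B\,v_c,
\end{align*}
and
\[
\tau=\sum_{Q\text{ of marked level}}\eta_Q\,(x-x_Q),\qquad\text{where }\eta_Q=\sum_{Q'\subset Q}\ \sum_{B\text{ of }Q'}\theta_B.
\]
Each $\eta_Q$ extends to a smooth function on $\R^n$ that is supported in $\hat Q$ and equals one near $Q\cap E$. Let $u^{\mathbf t}\colon\R^n\setminus E\to\R^N$ be the list of all these maps, with $\tau$ last. Thus
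\[
N=n\big(m^2+(n+5)m+1\big).
\]
We write $u$ for the map that belongs to the standard labelling.

The \emph{pattern} of a cube $Q$ of level $k$ consists of the parity of $k$, the numbers $T_{k-3},\dots,T_{k+3}$, and the positions $\iota$ of $Q$, of its parent and of its grandparent. Let $j_k$ be the number of marked levels below $k$.

\begin{lemma}\label{lem:pattern}
Let $Q$ have level $k$ and pattern $\mathfrak p$. Let $T\geq2$, and suppose that $T_i\leq T$ for $|i-k|\leq3$.
\begin{enumerate}
\item There is a smooth map $\Gamma_{\mathfrak p}$ on $\R^2\times\zeta_Q(Y_Q^*)$, depending only on $\mathfrak p$, such that
\[
Du^{\mathbf t}(x)=j_k\II+\mu_k\Gamma_{\mathfrak p}(t_Q,\zeta_Q(x))\qquad\text{for all labellings $\mathbf t$ and all }x\in Y_Q^*.
\]
For $t_Q\in[0,1]^2$ we have $|\Gamma_{\mathfrak p}|+|D\Gamma_{\mathfrak p}|\leq T^C$, and all blocks of $u^{\mathbf t}$ except $\tau$ are bounded by $T^C\mu_kr_k$ on $Y_Q^*$.
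\item Let $Q'$ be a cube whose level has the parity of $k$ and whose pattern is not $\mathfrak p$. Suppose that $\mathbf t$ has labels in $[0,1]^2$ within tree distance $4$ of $Q$, and that $\mathbf t'$ has labels in $[0,1]^2$ within tree distance $4$ of $Q'$. Then $|t_Q-t'_{Q'}|\geq T^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:disjoint}, only balls of $Q$ and of adjacent cubes contribute on $Y_Q^*$. Through the composition with $\Phi_c$, the balls of cubes at tree distance $2$ enter as well. In the coordinates $\zeta_Q$, all these balls, their colours, the centres of their cubes and the ratios of their amplitudes to $\mu_k$ are determined by $\mathfrak p$. The labels of adjacent cubes are affine functions of $t_Q$, determined by $\mathfrak p$, with coefficients at most $CT^2$. The fields $v$ and $v_c$ scale like $\mu_k^2r_k$, so all blocks except $\tau$ scale like $\mu_kr_k$.

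In $D\tau$, each of the $j_k$ marked ancestors of $Q$ contributes $I$. The only other contributions come from $Q$ or its children, if their level is marked. In that case $\mu_k$ is determined by $\mathfrak p$ because of (P2). This proves the formula. The bounds follow from the product and chain rules, since all radii involved are at least $r_k/(CT)$ and at most $m$ of the balls $8B$ contain any given point.

(b) We have $t_Q^+\in S_{T_k}S_{T_{k+1}}S_{T_{k+2}}S_{T_{k+3}}([0,1])$. Likewise $t_Q^-$ lies in the image of $[0,1]$ under the composition of the three maps $S_e$ that belong to $Q$, its parent and its grandparent. The same holds for $Q'$. These seven indices and the parity determine the pattern, so one of the two strings of indices differs between $Q$ and $Q'$. Consider the first place where it does. The interval $S_l([0,1])$ has length at least $(Cl^2)^{-1}$, and at least that distance from every other $S_{l'}([0,1])$. As the indices of $Q$ are at most $CT$, the claim follows.
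\end{proof}

\subsection{Rigidity and smoothness of the range}
A \emph{state} is a triple $(\mathbf t,Q,x)$ such that $x\in Y_Q^*$ and all labels within tree distance $5$ of $Q$ lie in $[0,1]^2$. Its \emph{value} is $Du^{\mathbf t}(x)$. Its \emph{complexity} is $\max_{|i-k|\leq5}T_i$, where $k$ is the level of $Q$. Let $K(T)$ consist of $0$ and of the matrices $\pi Du^{\mathbf t}(x)$ for all states of complexity at most $T$.

\begin{lemma}\label{lem:KT}
For $T\geq2$ the set $K(T)+L$ is $T^C$-rigid. The estimate holds for all bounded $w$ satisfying \eqref{eq:null}.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:criterion} with the colours as index set. Denote the blocks of $z\in\M$ by $z(\xi_c)$, $z(\alpha_c)$, and so on. Let $\mathsf a_c$ keep the blocks $\xi_c$ and $\alpha_c$, and let $\mathsf b_c$ keep the blocks $\beta_{cc'}$ for all $c'$. Put
\[
\omega_c(z)=[z(\alpha_c),z(\xi_c)],\qquad\sigma_c(z)=\sum_{c'}[z(\beta_{cc'}),z(\xi_{c'})],\qquad\nu_c(z)=\sum_i[z(\psi_c^i),z(\psi_c^i)].
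\]
These data depend only on $n$. Let $K_c$ consist of $0$ and of those elements of $K(T)$ that come from a state of complexity at most $T$ with $x\in3B$ for a ball $B$ of colour $c$.

On a ball $B$ of $Q$ with colour $c$ we have $D\xi_c=\mu_QI$. Since $[a,I]=\tr a$ and $\sum\theta_B=1$,
\begin{equation}\label{eq:forms}
\sum_c\omega_c(Du^{\mathbf t})=\di v,\qquad\sigma_c(Du^{\mathbf t})=\di v_c.
\end{equation}
By Lemma~\ref{lem:pattern}(a), $|\pi Du^{\mathbf t}|\leq T^C\mu$ for the states in question. So (R1) and (R3) follow from \eqref{eq:div} and \eqref{eq:vc}. The field $\mathsf a_cDu^{\mathbf t}$ vanishes outside the balls $2B$ of colour $c$, and $\mathsf b_cDu^{\mathbf t}$ vanishes inside them. This is (R2).

It remains to check (R4). Let $B$ be a ball of $Q$ with colour $c$, and write $\zeta=\zeta_Q(x)$. On $4B$ the blocks $D\psi_c^i$ are
\[
\mu_QI,\qquad\mu_Qt_Q^-I,\qquad\mu_Qt_Q^+I,\qquad\mu_Q(\zeta_jI+\zeta\otimes e_j)\quad(1\leq j\leq n).
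\]
They are therefore the image of $\mu_QX_Q(x)$ under a fixed injective linear map. We have $[I,I]=n$, and $[a,a]=(n+2)\zeta_j^2$ for $a=\zeta_jI+\zeta\otimes e_j$. So $\nu_c$ evaluated on the image of any $X\in\R^{n+3}$ is at least $|X|^2$.

Let $z,z'\in K_c\setminus\{0\}$ come from points $x\in3B$ and $x'\in3B'$, where $B,B'$ are balls of colour $c$ of cubes $Q,Q'$. These cubes are equal or adjacent to the cubes of the two states, so Lemma~\ref{lem:pattern} applies to them. Write $X=(1,t,\zeta)$ and $X'=(1,t',\zeta')$ for the corresponding vectors. They are bounded, so
\begin{equation}\label{eq:nu}
\nu_c(z-z')^{1/2}\geq|\mu_QX-\mu_{Q'}X'|\geq C^{-1}\big(|\mu_Q-\mu_{Q'}|+\max\{\mu_Q,\mu_{Q'}\}|X-X'|\big).
\end{equation}
If $|X-X'|\geq T^{-C_1}$, then (R4) follows from $|z|+|z'|\leq T^C\max\{\mu_Q,\mu_{Q'}\}$. Suppose that $|X-X'|<T^{-C_1}$, with $C_1$ large. Then $Q$ and $Q'$ have the same pattern by Lemma~\ref{lem:pattern}(b), and the segment from $\zeta$ to $\zeta'$ lies in $\zeta_Q(Y_Q^*)$. By Lemma~\ref{lem:pattern}(a), $|z-z'|$ is at most $T^C$ times the last expression in \eqref{eq:nu}. Finally, if $z'=0$, then $\nu_c(z)\geq\mu_Q^2\geq T^{-C}|z|^2$.
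\end{proof}

Let $K$ be the closure of the set of values of all states, and let $K_0\subset K$ be the closure of $Du(\R^n\setminus E)$. Allowing non-standard labels has the following effect.

\begin{lemma}\label{lem:manifold}
Suppose that, along every sequence of states with bounded values and levels $k$, the quantities $j_k$, $\mu_k$, $\mu_k^{-1}$ and $\max_{|i-k|\leq6}T_i$ are bounded. Then $K$ is a smooth submanifold near each point of $K_0$. In particular, $\dist^2(\cdot,K)$ is smooth near $K_0$.
\end{lemma}

\begin{proof}
Let $z_0=\lim Du(x_l)$, where $x_l\in\frac12B_l$ for a ball $B_l$ of a cube $Q_l$. After passing to a subsequence, the pattern $\mathfrak p$, the amplitude $\bar\mu$ and the number $j$ that belong to $Q_l$ do not depend on $l$. The same can be arranged for the ball $\zeta_{Q_l}(B_l)$ and its colour $c$. We may also assume that $(t_{Q_l},\zeta_{Q_l}(x_l))\to(t_0,\zeta_0)$. Consider
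\[
\Xi(t,\zeta)=j\II+\bar\mu\,\Gamma_{\mathfrak p}(t,\zeta)\qquad\text{for $(t,\zeta)$ near $(t_0,\zeta_0)$.}
\]
Then $\Xi(t_0,\zeta_0)=z_0$. The map $\Xi$ is an embedding, because $(t,\zeta)$ is a linear function of its $\psi_c$-blocks.

The standard labels within tree distance $5$ of $Q_l$ stay in a compact subset of $(0,1)^2$. Changing the label of $Q_l$ changes them by a bounded multiple of that change, uniformly in $l$. So all $\Xi(t,\zeta)$ with $(t,\zeta)$ near $(t_0,\zeta_0)$ are values of states.

Conversely, let a state have its value $Du^{\mathbf t}(x)$ close to $z_0$. Since $z_0(\xi_c)=\bar\mu I\neq0$, we have $x\in2B$ for a ball $B$ of colour $c$ of some cube $Q$. The $\psi_c$-blocks show that $\mu_QX_Q(x)$ is close to $\bar\mu(1,t_0,\zeta_0)$. Amplitudes are integer powers of $\lambda$, so $\mu_Q=\bar\mu$. By Lemma~\ref{lem:pattern}(b), $Q$ has pattern $\mathfrak p$. By Lemma~\ref{lem:pattern}(a), the value differs from $\Xi(t_Q,\zeta_Q(x))$ by an integer multiple of $\II$, and by closeness this multiple is zero. Thus $K$ coincides with the image of $\Xi$ near $z_0$.
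\end{proof}

\begin{lemma}\label{lem:singular}
The map $u$ has no $C^1$-extension to a neighbourhood of any point of $E$.
\end{lemma}
\begin{proof}
Suppose that it has one near $x_0\in E$. For each $c$ there are points of $\R^n\setminus E$ arbitrarily close to $x_0$ that lie outside all balls $2B$ of colour $c$. To find them, take a point in the shell of a small cube containing $x_0$, and if it lies in some $2B$, move it into $3B\setminus2B$. Hence $\mathsf a_cDu(x_0)=0$ for all $c$, and $\sum_c\omega_c(Du(x_0))=0$. But by \eqref{eq:forms}, \eqref{eq:div} and (P2), $\sum_c\omega_c(Du)\geq\lambda^{-2}$ on shells arbitrarily close to $x_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
In both parts we shall have $\mathscr L^n(E)=0$ and $u\in W^{1,p}_\loc(\R^n;\R^N)$, and we shall find $F\geq0$ that vanishes on $K_0$. Then $F(Du)=0$ almost everywhere, so $u$ is a local minimiser. As $u$ is smooth outside $E$, Lemma~\ref{lem:singular} gives $\Sigma_u=E$.

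To measure $E$ we use the probability measure on $E$ that gives equal mass to all cubes of the same level. A cube of level $k\geq0$ has mass $r_k^n/\mathscr L^n(E_k)$, and a ball of radius at most $r_k$ meets at most $C$ such cubes.

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part {\rm(b)}]
Fix $T\geq5$ and $\vartheta\in[0,1]$. Take $T_k\in\{1,T\}$ such that the number $b_k$ of branching levels below $k$ satisfies $b_k/k\to\vartheta$. There are $2^{nb_k}$ cubes of level $k$, of side $2^{-k}(1-1/T)^{b_k}$. The obvious covering and the mass distribution principle give
\[
\dim_{\mathscr H}E=\frac{n\vartheta\log2}{\log2+\vartheta\log\frac T{T-1}}.
\]
This equals the given $s\in[0,n)$ for suitable $T$ and $\vartheta$.

Here $\mu_k=1$, $j_k=0$ and $\tau=0$. By Lemma~\ref{lem:pattern}(a), $Du$ is bounded and $u(x)\to0$ as $x\to E$. So $u$, extended by zero, is Lipschitz on $\R^n$. The set $K$ is compact, and it is rigid by Lemma~\ref{lem:KT}. By Lemma~\ref{lem:manifold}, $H=\dist^2(\cdot,K)$ is smooth near $K_0$. Proposition~\ref{prop:integrand} now provides $F$, with \eqref{eq:controlled} and, for $p=2$, with $F-\ell|\cdot|^2$ polyconvex.
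\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, part {\rm(a)}]
Let $C_1\geq1$ be a common value for the exponents $C$ in Lemmas~\ref{lem:pattern} and~\ref{lem:KT}. Let $C_*$ be the constant of Proposition~\ref{prop:glue} for $\Lambda_0=4^{C_1}$. Fix an integer $M_0\geq\max\{5,C_*\}$ and put
\[
M_{j+1}=M_j^2,\qquad b=C_1(1+C_*),\qquad m_j=\lceil b\log M_j/\log\lambda\rceil.
\]
From level $0$ on, the programme consists of consecutive stages $j=0,1,2,\dots$. Stage $j$ consists of the following levels, in this order:
\begin{itemize}
\item $m_j$ falling levels, then $10$ neutral levels;
\item $M_j$ branching levels with $T_k=M_j$;
\item $10$ neutral levels, then $m_j$ rising levels, then one marked level.
\end{itemize}
Conditions (P1) and (P2) hold. We have $\mu_k\leq1$, and $j_k=j$ throughout stage $j$.

\emph{The integrand.} A state of complexity greater than $4$ lies within five levels of a branching level of some stage $j$. It has complexity $M_j$ and amplitude at most $M_j^{-b}$. Put $\Lambda_j=M_j^{C_1}$ and $\varepsilon_j=M_j^{C_1-b}=\Lambda_j^{-C_*}$. By Lemma~\ref{lem:pattern}(a), the value of such a state lies in $\overline B(j\II,\varepsilon_j)$. In particular, all states satisfy
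\begin{equation}\label{eq:nearline}
|Du^{\mathbf t}(x)-j_k\II|\leq C.
\end{equation}
So $\pi K$ is bounded. Moreover, a bounded set contains values from only finitely many stages, and Lemma~\ref{lem:manifold} applies.

Let $K_*=\overline{K(4)}+L$. This set is $\Lambda_0$-rigid by Lemma~\ref{lem:KT}, and hypothesis (a) of Proposition~\ref{prop:glue} has just been checked. A state with value in $B(j\II,\frac12)$ has complexity at most $M_j$. Hence $K\cap B(j\II,\frac12)\subset\overline{K(M_j)}+L$ is $\Lambda_j$-rigid, which is hypothesis (b). The function $H$ of Proposition~\ref{prop:glue} thus satisfies (D1) and (D2). It vanishes on $K_0$ and is smooth near $K_0$. Proposition~\ref{prop:integrand} provides $F$.

\emph{The minimiser.} All blocks of $u$ except $\tau$ have bounded gradient and tend to zero at $E$, by Lemma~\ref{lem:pattern}(a) and the choice of $b$. They extend by zero to Lipschitz maps. Each non-branching level multiplies $\mathscr L^n(E_k)$ by $2^{-n}$, so $\mathscr L^n(E)=0$. The contribution of the $j$-th marked level to $\tau$ is smooth, has gradient bounded by $C$ because of (P1), and is supported in a subset of $E_0$ of measure at most $C2^{-j}$. So $\tau$ has compact support and belongs to $W^{1,r}(\R^n)$ for every $r<\infty$.

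By \eqref{eq:nearline}, the trace-free part of $D\tau$ is bounded. By ellipticity, $D\tau$ is obtained from it by a Fourier multiplier that is smooth away from the origin and homogeneous of degree zero; see the proof of \cite[Prop.~4.1]{CG}. Such multipliers map compactly supported bounded functions into $\mathrm{BMO}$. Thus $Du\in\mathrm{BMO}$.

\emph{The size of $E$.} The branching levels of stage $j$ multiply $\mathscr L^n(E_k)$ by $(1-1/M_j)^{nM_j}\geq4^{-n}$. The other levels of that stage multiply it by $2^{-n(2m_j+21)}$. The total factor is at least $M_j^{-C_2}$, with $C_2=C_2(n)$. If $k$ belongs to stage $j\geq1$, then $k\geq M_{j-1}$, and so
\[
\mathscr L^n(E_k)\geq\prod_{i\leq j}M_i^{-C_2}\geq M_j^{-2C_2}=M_{j-1}^{-4C_2}\geq k^{-4C_2}.
\]
Put $\gamma^*=4C_2$. Since $r_k\leq2^{-k}$, a cube of level $k$ has mass at most $Cr_k^n|\log r_k|^{\gamma^*}$. Every small ball of radius $r$ therefore has mass at most $Cr^n|\log r|^{\gamma^*}$. By the mass distribution principle, $\mathscr H^{n,\gamma^*}(E)>0$, and hence $\dim_{\mathscr H}E=n$.
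\end{proof}

\section{Extensions}\label{sec:ext}
The last remark of \cite{CG} raises the problem of dimension reduction for minimisers with bounded $\A u$, and notes that their gradients are in general only known to be in $\mathrm{BMO}$. By Theorem~\ref{thm:lower}(a), the information $Du\in\mathrm{BMO}$ does not suffice under (H1)--(H3). Boundedness of $\A u$ does suffice.

\begin{corollary}\label{cor:bounded}
Let $\A$ be elliptic, let $F$ satisfy {\rm(H1)--(H3)}, and let $u$ be a local minimiser with $\A u\in L^\infty_\loc(\Omega;W)$. Then $\dim_{\mathscr H}(\Sigma_u\cap\omega)<n$ for every $\omega\Subset\Omega$.
\end{corollary}
\begin{proof}
Repeated use of Lemma~\ref{lem:korn} and Sobolev's embedding on cut-offs of $u$ shows that $u$ is locally bounded. So $\A(\eta u)$ is bounded for every $\eta\in C_c^\infty(\Omega)$, and $Du\in\mathrm{BMO}_\loc$ by the multiplier argument used above. For small balls $B$ centred in $\omega$, the vectors $\pi_\A((Du)_{2B})=(\A u)_{2B}$ are uniformly bounded. There are thus $A_B\in\ker\pi_\A$ with $|(Du)_{2B}-A_B|\leq C$. By the John--Nirenberg inequality, $\fint_{2B}|Du-A_B|^p\leq M$ with $M$ independent of $B$. The map $u-A_Bx$ is a local minimiser with the same singular set as $u$. By Lemma~\ref{lem:porous}, $\Sigma_u\cap\omega$ is uniformly porous, and the conclusion follows as in the proof of Theorem~\ref{thm:upper}.
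\end{proof}

\begin{remark}[The critical exponent]
Let $\gamma(n,p)$ be the supremum of all $\gamma$ such that $\mathscr H^{n,\gamma}(\Sigma_u)=0$ for all elliptic $\A$, all $F$ satisfying {\rm(H1)--(H3)} and all local minimisers $u$. Theorems~\ref{thm:upper} and~\ref{thm:lower} show that
\[
\min\Big\{1,\frac1{p-1}\Big\}\leq\gamma(n,p)\leq\gamma^*(n)<\infty.
\]
The exact value remains open. Our examples also give no information for small $N$, for instance for $N=n$.
\end{remark}

\end{document}
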